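\documentclass[reqno,11pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[hmargin=1in,vmargin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\ep}{\varepsilon}

\title{Power-law estimates for generalized Forchheimer flows\\ in heterogeneous porous media near the percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article studies generalized Forchheimer flows in a medium of unit cells, each of which is permeable with probability $\rho$ and impermeable otherwise. In every dimension $n\ge3$ we prove that the mean permeability of a cube of side $L$ is at most $C[L^{-\delta}+(\rho-\rho_c)_+^\delta]$, where $\rho_c$ is the percolation threshold and $\delta=\delta(n)>0$. This is the upper half of the power law predicted by percolation theory. To our knowledge, no bound of this kind was available in dimension three. As a consequence, the Darcy and the inertial resistances of the medium diverge at least like powers, and at the threshold the pressure spreads polynomially more slowly than by diffusion. We also show that slabs percolate once their thickness exceeds a power of the inverse permeability. The proof combines a bilinear estimate for streamlines with the two-arm inequality and a sprinkling argument.
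\end{abstract}

\section{Introduction}\label{intro}

Darcy's law relates the velocity of a fluid in a porous medium linearly to the pressure gradient. For fast flows it is replaced by the nonlinear Forchheimer equations, see \cite{ABHI}. In natural media the coefficients of these laws vary greatly from point to point. Celik and Hoang \cite{CH1,CH2} allowed them to be singular and degenerate, and estimated the pressure and its time derivative. Their estimates rest on a weighted Poincar\'e-Sobolev inequality, which requires the medium to be well connected.

The most severe heterogeneity occurs when part of the medium is impermeable and the rest is barely connected. Such an inequality is then unavailable, and the first question is how much fluid can pass at all. Percolation was introduced as a model of this situation \cite{BH}. It predicts that the permeability vanishes like $(\rho-\rho_c)^t$ at the threshold, with $t\approx2$ in three dimensions. This law is widely used for flows in rocks \cite{Sahimi}.

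Rigorous results are few, and several of them are stated for the bond model. The permeability is positive above the threshold \cite{CC,GM}, and is at most a multiple of the density of the infinite cluster \cite{CC}. This gives a power-law upper bound where one is known for that density, namely in the plane \cite{Kesten} and in high dimensions \cite{HS}. In dimension three, half-spaces do not percolate at $\rho_c$ \cite{BGN}, and the maximal flow per unit area vanishes there \cite{Zhang}, but these results give no rate. Neither would the continuity of the density at $\rho_c$, which is not used here. The high-contrast theory of \cite{AK,AKL} bounds the homogenization length in terms of an ellipticity ratio, and such a ratio is not controlled near the threshold. We know of no earlier power-law bound for the permeability when $3\le n\le6$.

We now present the model. Let $n\ge3$, let $L$ be a positive integer, and set $U=(0,L)^n$ and $\Gamma=\partial U$. Each site $z\in\Z^n$ is independently \emph{open}, $\omega(z)=1$, with probability $\rho$, and \emph{closed}, $\omega(z)=0$, otherwise. Denote by $\rho_c\in(0,1)$ the critical probability for the existence of an infinite nearest-neighbor path of open sites. The cell $z+(0,1)^n$ is permeable if $z$ is open. The fluid occupies the interior $U_\omega$ of the union of the closures of the permeable cells in $U$.

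In $U_\omega$ the velocity $v$ and the pressure $p$ obey
\begin{equation}\label{forch}
g(x,|v|)v=-\nabla p,\qquad g(x,s)=\sum_{i=0}^Na_i(x)s^{\alpha_i},\qquad 0=\alpha_0<\dots<\alpha_N .
\end{equation}
The case $N=0$ is Darcy's law. Solving for $v$ gives $v=-K(x,|\nabla p|)\nabla p$ with $0<K\le1/a_0(x)$. For a slightly compressible fluid and porosity $\phi$, the problem of \cite{CH1,CH2} becomes
\begin{equation}\label{ibvp}
\begin{cases}
\phi(x)\,\partial_tp=\nabla\cdot(K(x,|\nabla p|)\nabla p)&\text{in }U_\omega\times(0,\infty),\\
p=\psi\ \text{ on }\partial U_\omega\cap\Gamma,\qquad v\cdot\nu=0\ \text{ on }\partial U_\omega\setminus\Gamma,\\
p(x,0)=p_0(x),
\end{cases}
\end{equation}
where $\nu$ is the outer normal. The \emph{permeability} of the sample is
\begin{equation}\label{kL}
k_L=L^{2-n}\inf\Big\{\int_{U_\omega}|\nabla f|^2dx:\ f\in H^1(U_\omega),\ f=1\text{ on }\{x_1=0\},\ f=0\text{ on }\{x_1=L\}\Big\}.
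\end{equation}
Our main estimate, valid for all $L$ and $\rho$, is
\begin{equation}\label{main}
\E_\rho\, k_L\le C\big[L^{-\delta}+(\rho-\rho_c)_+^{\delta}\big],\qquad C=C(n),\quad\delta=\delta(n)>0.
\end{equation}
In particular, the exponent $t$, if it exists, is positive in every dimension $n\ge3$. Our $\delta$ is very small, and we do not prove a matching lower bound.

The argument is by contradiction. Suppose that the critical medium conducts well at a scale $r$. First, it still conducts after a fraction $\ep\gg1/r$ of the sites is closed. Second, every long cluster is then separated from other long clusters by a single closed site in nearly $r$ places, on average. This is the main new step. It holds however unevenly the current is distributed, because it uses two transversal families of streamlines at once. Reopening the fraction $\ep$ therefore merges the long clusters with overwhelming probability, and this produces percolation below $\rho_c$.

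The two-arm inequality used here is due to Aizenman, Kesten and Newman \cite{AKN}, see also \cite{GGR}. Improving it by means of volume bounds is an idea of Cerf \cite{Cerf}, see also \cite{Hutch}. Counting the boundary sites of a cluster and opening them by sprinkling follows \cite{GM,DT}, and the merging of clusters is modeled on \cite{BT}.

Section \ref{aux} contains the geometric lemmas on lattice paths. Section \ref{review} reviews the facts from percolation theory that we need. In section \ref{cond} we estimate the conductance of the network of open sites. The four steps are Propositions \ref{window}--\ref{criterion}, and they are combined in Theorem \ref{network}. Section \ref{flows} returns to the porous medium. Theorem \ref{perm} contains \eqref{main} and the bound for the thickness of percolating slabs, and Theorem \ref{forchthm} treats steady and time-dependent Forchheimer flows.

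\section{Auxiliaries}\label{aux}

Throughout, $C$ and $c$ denote positive constants that depend only on $n$ and may change from line to line. We write $|\cdot|$ for the Euclidean norm and for cardinality. Diameters are taken in the maximum norm. The sets $B_r(x)$ and $S_r(x)$ are the ball and the sphere in $\Z^n$ for that norm, and $x$ is omitted when $x=0$. For $A\subset\Z^n$, let $\partial A$ be the set of sites outside $A$ that are adjacent to $A$, and let $\bar A=A\cup\partial A$. A \emph{path} $\gamma=(\gamma_0,\dots,\gamma_k)$ is a sequence of sites in which consecutive sites are adjacent. Its length is $|\gamma|=k$. Let $\mathfrak G$ be the group generated by the permutations and sign changes of the coordinates.

We recall the isoperimetric inequality in a discrete cube $G$, see \cite{BL}. If $E\subset G$ and $|E|\le|G|/2$, then
\begin{equation}\label{iso}
|\{x\in E:\ x\text{ has a neighbor in }G\setminus E\}|\ge c|E|^{(n-1)/n}.
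\end{equation}

The first lemma is a form of a known topological fact about sums of curves, cf. \cite{BJJ}.

\begin{lemma}\label{sum}
Let $\gamma^1,\gamma^2,\gamma^3$ be paths from $0$ to $w_1,w_2,w_3$. Then the set of all sums $\gamma^1_i+\gamma^2_j+\gamma^3_l$ has at least $c|w_1\wedge w_2\wedge w_3|$ elements.
\end{lemma}
\begin{proof}
Assume that the wedge product is not zero. Project onto three coordinates for which the images $w_i'$ satisfy $|\det(w_1',w_2',w_3')|\ge c|w_1\wedge w_2\wedge w_3|$. Parametrize the projected polygonal curves by $h_i:[0,1]\to\R^3$, and extend them by $h_i(t+1)=h_i(t)+w_i'$. The map $h(t_1,t_2,t_3)=\sum_ih_i(t_i)$ differs from an invertible linear map by a bounded continuous function. By Brouwer's theorem it is onto $\R^3$. Hence the translates of $h([0,1]^3)$ by the lattice $\sum_i\Z w_i'$ cover $\R^3$, and $h([0,1]^3)$ has volume at least $|\det(w_1',w_2',w_3')|$. Each of its points is within distance $3$ of the projection of one of the sums.
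\end{proof}

\begin{lemma}\label{straight}
For each $\theta\in(0,1)$ there is $\kappa\ge1$ with the following property. Let $\gamma$ be a path whose endpoints are at distance at least $r>0$, and let $|\gamma|\le Mr$. Then there are $t_1<t_2$ such that $D=|\gamma_{t_2}-\gamma_{t_1}|\ge rM^{-\kappa}$, and $\gamma_t$ is within distance $\theta D$ of the segment $[\gamma_{t_1},\gamma_{t_2}]$ for $t_1\le t\le t_2$.
\end{lemma}
\begin{proof}
Let $q=1+1/\kappa$. Choose $t_1<t_2$ to maximize $Q=|\gamma_{t_2}-\gamma_{t_1}|^q/(t_2-t_1)$. Comparison with the whole path, and the bound $D\le t_2-t_1$, give $r^{1/\kappa}/M\le Q\le D^{1/\kappa}$. Thus $D\ge rM^{-\kappa}$. For $t_1\le t\le t_2$, maximality gives
\[
|\gamma_t-\gamma_{t_1}|^q+|\gamma_{t_2}-\gamma_t|^q\le Q(t_2-t_1)=D^q.
\]
By convexity, $|\gamma_t-\gamma_{t_1}|+|\gamma_{t_2}-\gamma_t|\le2^{1/(\kappa+1)}D$. For large $\kappa$ this ellipsoid lies within distance $\theta D$ of the segment.
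\end{proof}

Fix a finite set $A\subset\Z^n$ and an integer $m\ge1$. For a path $\gamma$ and $y\in\partial A$, let $E(\gamma,y)$ be the set of times $t<|\gamma|$ for which there is $t'\in(t,|\gamma|]$ such that the path
\[
(y+\gamma_i-\gamma_t)_{t<i\le t'}
\]
is disjoint from $\bar A$ and has diameter at least $m$. In words, $\gamma$ escapes from $\bar A$ when it is translated so as to be at $y$ at time $t$. The next lemma is the bilinear estimate.

\begin{lemma}\label{bilinear}
There are $\kappa\ge1$ and $c_1>0$, depending only on $n$, such that the following holds. Let $\gamma$ be a path whose endpoints are at distance at least $r$, let $|\gamma|\le Mr$, and let $1\le m\le c_1rM^{-\kappa}$. Then every finite connected set $A$ of diameter at least $m$ satisfies
\[
\sum_{O\in\mathfrak G}\sum_{y\in\partial A}|E(O\gamma,y)|^2\ge c\,m^3.
\]
\end{lemma}
\begin{proof}
\textbf{Step 1.} For a unit vector $e$, the vectors $Oe$, $O\in\mathfrak G$, span $\R^n$. By compactness there are $O_1,O_2,O_3\in\mathfrak G$ such that the vectors $e^i=O_ie$ satisfy $|e^1\wedge e^2\wedge e^3|\ge c$. Hence there is $u\in\R^n$ with
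\[
u\cdot e^i=1\quad(i=1,2,3),\qquad|u|\le C.
\]
The three planes spanned by pairs of the $e^i$ have only the origin in common. By compactness again,
\begin{equation}\label{pair}
\max_{i<j}|w\wedge e^i\wedge e^j|\ge c|w|\quad\text{for all }w\in\R^n.
\end{equation}

\textbf{Step 2.} We fix $\theta$ small in terms of these constants, take $\kappa$ from Lemma \ref{straight}, and then fix $c_1\le\theta$ small. Let $t_1,t_2,D$ be given by that lemma, so that $1\le m\le c_1D$. Put $k=t_2-t_1$ and $\zeta_t=\gamma_{t_1+t}-\gamma_{t_1}$ for $0\le t\le k$. Apply Step 1 to $e=\zeta_k/D$, and set $\zeta^i=O_i\zeta$. Let $k'$ be the first time at which $e\cdot\zeta_t\ge D/8$. Since $\zeta$ stays within $\theta D$ of $[0,De]$, we have
\begin{equation}\label{heights}
\begin{gathered}
u\cdot\zeta^i_k=D,\qquad u\cdot\zeta^i_t\ge-C\theta D\quad(0\le t\le k),\\
u\cdot\zeta^i_t\le D/8+C\theta D\quad(0\le t\le k'),\qquad|\zeta^i_{k'}-De^i/8|\le C\theta D.
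\end{gathered}
\end{equation}
Translate $A$ so that the maximum of $u\cdot x$ over $A$ is attained at $0$. Then $u\cdot x\le C$ on $\bar A$. There is a path $\xi$ in $A\cap B_m$ from $0$ to a site $w$ with $|w|\ge m/2$. By \eqref{pair} and \eqref{heights}, after relabeling, $|w\wedge\zeta^1_{k'}\wedge\zeta^2_{k'}|\ge cmD^2$. Lemma \ref{sum} shows that
\[
Z=\{\xi_l-\zeta^1_s-\zeta^2_t:\ 0\le l\le|\xi|,\ 0\le s,t\le k'\}
\]
has at least $cmD^2\ge cm^3$ elements. Also, $u\cdot z\ge-D/4-C\theta D-Cm$ for $z\in Z$.

\textbf{Step 3.} Let $z\in Z$. There are pairs $(s,t)\in\{0,\dots,k\}^2$ with $z+\zeta^1_s+\zeta^2_t\in\bar A$. Choose one for which $s+t$ is largest, and put $y=z+\zeta^1_s+\zeta^2_t$. Then
\[
y+\zeta^1_{s'}-\zeta^1_s=z+\zeta^1_{s'}+\zeta^2_t\notin\bar A\quad\text{for }s<s'\le k.
\]
Moreover, by \eqref{heights},
\[
u\cdot(z+\zeta^1_k+\zeta^2_t)\ge\tfrac34D-C\theta D-Cm\ge\tfrac12D,
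\]
while $u\cdot y\le C$. Hence $s<k$, $y\in\partial A$, and the path $(y+\zeta^1_{s'}-\zeta^1_s)_{s<s'\le k}$ has diameter at least $cD-C\ge m$. Thus $t_1+s\in E(O_1\gamma,y)$. In the same way, $t_1+t\in E(O_2\gamma,y)$. The triple $(y,s,t)$ determines $z$. Therefore
\[
|Z|\le\sum_{y\in\partial A}|E(O_1\gamma,y)|\,|E(O_2\gamma,y)|,
\]
and Cauchy's inequality gives the claim.
\end{proof}

\section{Reviews}\label{review}

We write $\Pp_\rho$ and $\E_\rho$ for probability and expectation, and drop $\rho$ when it is fixed. Set
\[
\rho^*=(1+\rho_c)/2,\qquad I=[\rho_c/2,\rho^*].
\]
A \emph{cluster of} $\Lambda\subset\Z^n$ is a connected component of the set of open sites in $\Lambda$. The symbol $\leftrightarrow$ denotes connection by an open path. We say that $\rho$ \emph{percolates in the slab of half-width $R$} if, with positive $\Pp_\rho$-probability, $\Z^2\times[-R,R]^{n-2}$ has an infinite cluster. This implies $\rho\ge\rho_c$.

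We use three known results.
\begin{enumerate}
\item[(a)] Harris' inequality \cite{Grimmett}: increasing events are positively correlated.
\item[(b)] The two-point bound \cite{Cerf}: for $\rho\ge\rho_c$, $s\ge1$ and $x,y\in B_s$,
\begin{equation}\label{twopoint}
\Pp_\rho(x\leftrightarrow y\text{ in }B_{2s})\ge c\,s^{-2n(n-1)}.
\end{equation}
\item[(c)] Dependent percolation \cite{LSS}: there is $\ep_0>0$ such that the following holds. Suppose that each edge of $\Z^2$ is good with probability at least $1-\ep_0$, and that families of edges at distance at least $7$ are independent. Then there is an infinite path of good edges with positive probability.
\end{enumerate}

Let $\mathsf T_R(y)$ be the event that $y$ is closed and adjacent to two distinct clusters of $B_R(y)$, both of which meet $S_R(y)$. Its probability $\pi_R$ is non-increasing in $R$. Let $\mathsf U(s,R)$ be the event that two distinct clusters of $B_R$ meet both $B_s$ and $S_R$. We include the proofs of the next two lemmas, since we need them in exactly these forms.

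\begin{lemma}[cf. \cite{AKN,GGR,Cerf}]\label{akn}
Let $\rho\in I$ and $R\ge2$. Let $\cA$ be the family of clusters of $B_{4R}$ that meet $S_{4R}$. Then
\begin{equation}\label{akn1}
R^n\pi_{5R}\le C\sqrt{\log R}\;\E\sum_{A\in\cA}|\bar A\cap B_R|^{1/2}+C.
\end{equation}
Consequently, $\pi_\ell\le C\ell^{-1/3}$ for all $\ell\ge1$.
\end{lemma}
\begin{proof}
Put $H(A)=\sum_{y\in\bar A\cap B_R}(\rho-\omega(y))$, and let $A^*$ be the union of the members of $\cA$. If $d(y)$ is the number of members of $\cA$ adjacent to $y$, then
\[
\sum_{A\in\cA}H(A)-H(A^*)=\rho\sum_{y\in B_R,\ y\text{ closed}}(d(y)-1)_+\ge\rho\sum_{y\in B_R}\mathbf 1_{\mathsf T_{5R}(y)}.
\]
Explore the cluster of a given site of $B_{4R}$, or explore $A^*$ starting from $S_{4R}$, by revealing one site at a time. The states successively revealed in $B_R$ are independent Bernoulli variables. For the resulting set $A$, the number $H(A)$ is their centered partial sum with $|\bar A\cap B_R|$ terms. Apply Hoeffding's inequality, with a union bound over the explorations and over the number of terms. With probability at least $1-R^{-n}$,
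\[
|H(A)|\le C\big(|\bar A\cap B_R|\log R\big)^{1/2}\quad\text{for all }A\in\cA\cup\{A^*\}.
\]
Since the square root is subadditive, taking expectations gives \eqref{akn1}. Finally, $|\cA|\le CR^{n-1}$ and $\sum_A|\bar A\cap B_R|\le CR^n$. So the sum in \eqref{akn1} is at most $CR^{n-1/2}$, and the last assertion follows.
\end{proof}

\begin{lemma}[cf. \cite{Cerf}]\label{surgery}
Let $b=2n^2+n$. If $\rho\ge\rho_c$ and $R>2s\ge2$, then $\Pp(\mathsf U(s,R))\le Cs^b\pi_{R-2s}$.
\end{lemma}
\begin{proof}
Fix $x,y\in B_s$. Condition on the cluster of $x$ in $B_R$ being a set $A$ that meets $S_R$ and satisfies $y\notin\bar A$. The sites outside $\bar A$ keep their original law. Let $E_1$ be the event that $y\leftrightarrow S_R$ in $B_R\setminus\bar A$. Let $E_2$ be the event that $y$ is joined in $B_{2s}\setminus\bar A$ to a neighbor of some $w\in\partial A\cap B_{2s}$. Every path from $y$ to $x$ enters $\bar A$ through $\partial A$. Hence $\Pp(E_2)\ge cs^{-2n(n-1)}$ by \eqref{twopoint}, and Harris' inequality gives
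\[
\Pp(E_1)\le Cs^{2n(n-1)}\Pp(E_1\cap E_2).
\]
On $E_1\cap E_2$ the event $\mathsf T_{R-2s}(w)$ occurs for some $w\in B_{2s}$. Now average over $A$ and sum over $x,y,w$.
\end{proof}

\section{Estimates for the conductance}\label{cond}

An edge of $\Z^n$ is \emph{open} if both of its endpoints are open. For an integer $r\ge1$, call $f:\Z^n\to\R$ \emph{admissible} if $f=1$ on $B_r$ and $f=0$ outside $B_{2r-1}$. Let $\nabla f(e)$ be the increment of $f$ along the edge $e$, and define
\[
\cC_r(\omega)=\min_{f\text{ admissible}}\ \sum_{e\text{ open}}|\nabla f(e)|^2,\qquad\sigma_r(\rho)=r^{2-n}\,\E_\rho\,\cC_r.
\]
A piecewise linear test function gives $\cC_r\le Cr^{n-2}$. So $\sigma_r\le C$, and $\sigma_r$ is a non-decreasing polynomial in $\rho$. For each $\omega$ we fix a minimizer $f_\omega$ with values in $[0,1]$. The \emph{current} is $j_\omega(e)=|\nabla f_\omega(e)|$ on open edges and $j_\omega(e)=0$ on the others. Thus $\sum_ej_\omega(e)^2=\cC_r(\omega)$.

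We first show that $\sigma_r$ is stable under changes of $\rho$ that are much larger than $1/r$.

\begin{proposition}\label{window}
Let $\beta=1/(24n)$. For $r\ge2$ and $\rho,\rho'\in I$,
\[
\big|\sqrt{\sigma_r(\rho)}-\sqrt{\sigma_r(\rho')}\big|\le Cr^{1-\beta}|\rho-\rho'|.
\]
\end{proposition}
\begin{proof}
Let $\omega^y$ and $\omega_y$ be obtained from $\omega$ by opening and by closing $y$, respectively. Then
\[
\frac d{d\rho}\E\,\cC_r=\sum_{y\in B_{2r}\setminus B_{r-1}}\E\Delta_y,\qquad\Delta_y=\cC_r(\omega^y)-\cC_r(\omega_y).
\]

\textbf{Step 1.} Put $f=f_{\omega^y}$ and $h=f_{\omega_y}$. By the Euler-Lagrange equations, $\cC_r(\omega^y)$ is the sum of $\nabla f\,\nabla h$ over the open edges of $\omega^y$, and $\cC_r(\omega_y)$ is the same sum over the open edges of $\omega_y$. Since $|\nabla h|\le1$,
\begin{equation}\label{boundA}
\Delta_y\le\sum_{e\ni y}j_{\omega^y}(e).
\end{equation}

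\textbf{Step 2.} Let $\ell=\lceil r^{1/(4n)}\rceil$. Call $y$ \emph{regular} if $B_\ell(y)\subset B_{2r-1}\setminus B_r$ and $\omega_y\notin\mathsf T_\ell(y)$. In this case, among the clusters of $B_\ell(y)$ in $\omega_y$ that are adjacent to $y$, at most one meets $S_\ell(y)$. If there is one, let $x_0$ be a neighbor of $y$ in it. Otherwise let $x_0=y$. Redefine $h$ to equal $h(x_0)$ at $y$ and on all the other adjacent clusters. The new function is admissible, and its energy in $\omega_y$ has not increased. Each open edge of $\omega^y$ at $y$ contributes either $0$ or $(h(x)-h(x_0))^2$, where $x\leftrightarrow x_0$ in $B_\ell(y)$ for $\omega_y$. By the Cauchy-Schwarz inequality along a connecting path,
\begin{equation}\label{boundB}
\Delta_y\le C\ell^n\sum_{e\subset B_\ell(y)}j_{\omega_y}(e)^2.
\end{equation}

\textbf{Step 3.} Use \eqref{boundB} for the regular sites, and \eqref{boundA} with the Cauchy-Schwarz inequality for the others. The expected number of the latter in $B_{2r}\setminus B_{r-1}$ is at most $C(r^n\pi_\ell+\ell r^{n-1})$. Since $\rho\in I$, the laws of $\omega^y$ and $\omega_y$ have bounded densities with respect to the law of $\omega$. Hence
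\[
\frac d{d\rho}\E\,\cC_r\le C\ell^{2n}\,\E\,\cC_r+C\big[(r^n\pi_\ell+\ell r^{n-1})\,\E\,\cC_r\big]^{1/2}.
\]
Divide by $r^{n-2}$, and use Lemma \ref{akn} and $\sigma_r\le C$. We obtain
\[
0\le\sigma_r'\le C\big[\ell^{2n}+r(\ell^{-1/3}+\ell/r)^{1/2}\big]\sqrt{\sigma_r}\le Cr^{1-\beta}\sqrt{\sigma_r}.
\]
Integration in $\rho$ gives the claim.
\end{proof}

Let $A\subset\Z^n$ be finite. A site $y\in\partial A$ is an \emph{$m$-exit} of $A$ if some open path in $\Z^n\setminus\bar A$ starts at a neighbor of $y$ and has diameter at least $m$. This event depends only on the sites outside $\bar A$. Define
\[
\Phi_m(\rho)=\inf\Big\{\sum_{y\in\partial A}\Pp_\rho(y\text{ is an $m$-exit of }A):\ A\text{ finite and connected},\ \operatorname{diam}A\ge m\Big\}.
\]

\begin{proposition}\label{exits}
Let $\kappa$ be as in Lemma \ref{bilinear}. There is $c_2=c_2(n)>0$ such that, if $1\le m\le c_2r\sigma_r(\rho)^{\kappa/2}$, then
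\[
\Phi_m(\rho)\ge c\,\sigma_r(\rho)\,m^3r^{-2}.
\]
\end{proposition}
\begin{proof}
\textbf{Step 1.} Direct each edge that carries current towards the smaller value of $f_\omega$. This gives a flow without cycles, which is conserved at the sites of $B_{2r-1}\setminus B_r$. It therefore decomposes into streamlines. That is, there are weights $w_\omega(\gamma)\ge0$, carried by open paths $\gamma$ in $B_{2r}$ from $S_r$ to $S_{2r}$ along which $f_\omega$ strictly decreases, such that $\sum_{\gamma\ni e}w_\omega(\gamma)=j_\omega(e)$. Write $e_t$ for the edge from $\gamma_t$ to $\gamma_{t+1}$. Each streamline satisfies
\begin{equation}\label{drop}
\sum_{t<|\gamma|}j_\omega(e_t)=1.
\end{equation}
It follows that $\sum_\gamma w_\omega(\gamma)=\sum_ej_\omega(e)^2=\cC_r$. Also, $\sum_\gamma w_\omega(\gamma)|\gamma|=\sum_ej_\omega(e)\le C(r^n\cC_r)^{1/2}$. Thus $\mu(\gamma)=\E w_\omega(\gamma)$ satisfies
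\[
\sum_\gamma\mu(\gamma)=\sigma_rr^{n-2},\qquad\sum_\gamma\mu(\gamma)|\gamma|\le Cr^{n-1}\sqrt{\sigma_r}.
\]
By Markov's inequality, at least half of the mass of $\mu$ is on paths with $|\gamma|\le Mr$, where $M=C\sigma_r^{-1/2}$.

\textbf{Step 2.} Fix $A$, a site $y\in\partial A$, and $x\in B_{2r}$. Consider
\[
Y_x(\omega)=\sum_\gamma w_\omega(\gamma)\sum_{t\in E(\gamma,y),\ \gamma_t=x}\frac1{j_\omega(e_t)}.
\]
Each edge at $x$ contributes at most $1$, so $Y_x\le2n$. If $Y_x(\omega)>0$, then $y$ is an $m$-exit of $A$ for the configuration $\omega$ translated by $y-x$. Hence $\Pp(y\text{ is an $m$-exit})\ge\E Y_x/(2n)$. Average over $x\in B_{2r}$. By \eqref{drop} and the Cauchy-Schwarz inequality,
\[
\sum_{t\in E(\gamma,y)}\frac1{j_\omega(e_t)}\ge|E(\gamma,y)|^2.
\]
Therefore
\[
\Pp(y\text{ is an $m$-exit})\ge cr^{-n}\sum_\gamma\mu(\gamma)|E(\gamma,y)|^2.
\]

\textbf{Step 3.} The law of $\omega$ is invariant under $\mathfrak G$. So the last inequality also holds with $E(O\gamma,y)$ in place of $E(\gamma,y)$, for each $O\in\mathfrak G$. Average over $O$, sum over $y$, and apply Lemma \ref{bilinear} to the paths with $|\gamma|\le Mr$. The result is at least $cr^{-n}\cdot\sigma_rr^{n-2}\cdot m^3$.
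\end{proof}

Next we show that a large number of exits forces long clusters to merge.

\begin{proposition}\label{merge}
Let $0<\rho_0<\rho_0+\ep\le1$ and $s\le R$. Then
\[
\Pp_{\rho_0+\ep}(B_s\not\leftrightarrow S_R)\le\Pp_{\rho_0}(B_s\text{ contains no open path of diameter}\ge m)+|B_R|\,e^{-\ep\Phi_m(\rho_0)/(2n)}.
\]
\end{proposition}
\begin{proof}
Sample $\omega$ from $\Pp_{\rho_0}$. Let each closed site become open after an independent exponential time of mean one, and let $\omega_t$ be the configuration at time $t$. Its parameter is at most $\rho_0+t$. Call a cluster of $\Z^n$ in $\omega_t$ \emph{marked} if it contains an $\omega$-open path of diameter at least $m$. Let $X_t$ be the number of marked clusters contained in $B_R$. It depends only on the sites of $B_{R+1}$. Opening a site never increases it, because the marks are determined by $\omega$.

Let $P_t$ be the number of pairs $(A,y)$ such that $A$ is counted in $X_t$ and $y$ is an $m$-exit of $A$ in $\omega$. For such a pair, $y$ is closed in $\omega_t$, and opening it joins $A$ to another marked cluster. Whether or not the new cluster lies in $B_R$, this lowers $X_t$ by at least one. A site $y$ belongs to at most $2n$ pairs, and it opens at rate one. Hence
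\[
\frac d{dt}\E X_t\le-\frac1{2n}\E P_t.
\]
The event that a given set $A$ is a marked cluster of $\omega_t$ depends only on the states and the opening times in $\bar A$. It is thus independent of the exits of $A$, and $\E P_t\ge\Phi_m(\rho_0)\E X_t$. By Gronwall's inequality, $\E X_\ep\le|B_R|e^{-\ep\Phi_m(\rho_0)/(2n)}$. Finally, if $X_\ep=0$, then every $\omega$-open path in $B_s$ of diameter at least $m$ is joined to $S_R$ in $\omega_\ep$.
\end{proof}

The last ingredient is a criterion for percolation that involves only two scales.

\begin{proposition}\label{criterion}
Let $\lambda=12(b+n+1)$, with $b$ as in Lemma \ref{surgery}. There is $s_0=s_0(n)$ with the following property. If $\rho\in[\rho_c,\rho^*]$, $s\ge s_0$ is an integer, and
\begin{equation}\label{nohole}
\Pp_\rho(B_s\not\leftrightarrow S_{s^{2\lambda}})\le s^{-2n\lambda},
\end{equation}
then some $\rho'<\rho$ percolates in the slab of half-width $s^{2\lambda}$.
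\end{proposition}
\begin{proof}
Put $R_0=s^\lambda$ and $R_1=10^{6n}R_0$. We take $s_0$ so large that $6R_1\le R_0^2$.

\textbf{Step 1.} Let $R\in[R_0,R_1]$ be even, and let $\cA$ be as in Lemma \ref{akn}. We regard $G=s\Z^n\cap B_{2R}$ as a discrete cube, whose neighboring points are at distance $s$. For $A\in\cA$, let $G(A)$ be the set of $x\in G$ such that $A$ meets $B_s(x)$. Each $x$ lies in at most $Cs^n$ of these sets. If $\bar A$ meets $B_R$, then $A$ crosses from $B_{R+1}$ to $S_{2R}$, and
\begin{equation}\label{GA}
|\bar A\cap B_R|\le Cs^n|G(A)|,\qquad|G(A)|\ge cR/s.
\end{equation}
Call $x\in G$ \emph{double} if $B_{2s}(x)$ meets two members of $\cA$, and let $W$ be the number of double points. At a double point the translate of $\mathsf U(2s,R)$ occurs. By Lemma \ref{surgery},
\begin{equation}\label{EW}
\E W\le C(R/s)^ns^b\pi_{R/2}.
\end{equation}

Let $\mathcal H$ be the event that every $B_s(x)$, $x\in G$, meets a member of $\cA$. By \eqref{nohole}, $\Pp(\mathcal H^c)\le CR^{-n}$. On $\mathcal H$, every point of $G(A)$ that has a neighbor in $G\setminus G(A)$ is double. Suppose that $|G(A)|\le|G|/2$ and that $\bar A$ meets $B_R$. Since $n\ge3$, we have $(n-1)/n\ge1/2+1/6$. By \eqref{iso} and \eqref{GA}, the set $G(A)$ then contains at least
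\[
c|G(A)|^{(n-1)/n}\ge c(R/s)^{1/6}s^{-n/2}|\bar A\cap B_R|^{1/2}
\]
double points. At most $Cs^n$ clusters have $|G(A)|>|G|/2$. Therefore, on $\mathcal H$,
\[
\sum_{A\in\cA}|\bar A\cap B_R|^{1/2}\le Cs^nR^{n/2}+Cs^{3n/2}(s/R)^{1/6}W.
\]
On $\mathcal H^c$ this sum is at most $CR^n$. Inserting these bounds and \eqref{EW} into \eqref{akn1} gives
\[
\pi_{5R}\le Cs^{b+n}\sqrt{\log R}\,\big(R^{-n/2}+R^{-1/6}\pi_{R/2}\big).
\]

\textbf{Step 2.} For large $s_0$, the factor before the parentheses is at most $s^{b+n+1}=R_0^{1/12}$. Thus
\[
\pi_{10R'}\le R_0^{1/12-n/2}+R_0^{-1/12}\pi_{R'}\quad\text{for }R'=10^iR_0,\ 0\le i<6n.
\]
Iterating, we find $\pi_{R_1}\le CR_0^{1/12-n/2}$. By Lemma \ref{surgery},
\begin{equation}\label{uniq}
\Pp(\mathsf U(2s,2R_1))\le Cs^b\pi_{R_1}\le CR_0^{1/6-n/2}\le CR_0^{-4/3}.
\end{equation}

\textbf{Step 3.} Call $x\in s\Z^n$ \emph{good} if $B_s(x)\leftrightarrow S_{3R_1}(x)$ and the translate of $\mathsf U(2s,2R_1)$ to $x$ does not occur. For each good $x$, choose an open path in $B_{3R_1}(x)$ that realizes the connection. If $x$ and $x'$ are neighboring good points, then both of their paths cross from $B_{2s}(x)$ to $S_{2R_1}(x)$. So the two paths are joined in $B_{2R_1}(x)$.

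Call an edge of the lattice $R_1\Z^2\times\{0\}^{n-2}$ good if all the points of $s\Z^n$ on it are good. An infinite path of good edges yields an infinite cluster in the slab of half-width $3R_1\le s^{2\lambda}$. By \eqref{nohole} and \eqref{uniq}, an edge fails to be good with probability at most $CR_0^{-1/3}$. This is less than $\ep_0$ when $s_0$ is large. The probability is a polynomial in $\rho$, so it is still less than $\ep_0$ for some $\rho'<\rho$. Families of edges at distance at least $7R_1$ are independent. Result (c) of section \ref{review} now applies to $\Pp_{\rho'}$.
\end{proof}

We now combine the four propositions.

\begin{theorem}\label{network}
Let $\delta_0=\beta/(4+6\kappa)$. There is $r_0=r_0(n)$ such that the following statements hold.
\begin{enumerate}
\item[\rm(i)] If $\rho\in[\rho_c,\rho^*]$, $r\ge r_0$ and $\sigma_r(\rho)\ge r^{-\delta_0}$, then some $\rho'<\rho$ percolates in the slab of half-width $r^{4\lambda}$.
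\item[\rm(ii)] For all $r\ge1$ and $\rho\in[0,1]$,
\[
\sigma_r(\rho)\le C\big[r^{-\delta_0}+r^2(\rho-\rho_c)_+^2\big].
\]
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Put $\ep=r^{-1+\beta/2}$ and $\rho_0=\rho-\ep$. For large $r$ we have $\rho_0\in I$, and Proposition \ref{window} gives
\[
\sqrt{\sigma_r(\rho_0)}\ge r^{-\delta_0/2}-Cr^{-\beta/2}\ge\tfrac12r^{-\delta_0/2}.
\]
Apply Proposition \ref{exits} at $\rho_0$ with $m=\lfloor c_22^{-\kappa}r^{1-\kappa\delta_0/2}\rfloor$, which lies in $[1,r]$ for large $r$. We obtain
\[
\ep\,\Phi_m(\rho_0)\ge c\,r^{\beta/2-(1+3\kappa/2)\delta_0}=c\,r^{\beta/4}.
\]
Since $\cC_r\le Cr^{n-2}$, we have $\Pp_{\rho_0}(\cC_r>0)\ge cr^{-\delta_0}$. When $\cC_r>0$, the ball $B_{2r}$ contains an open path of diameter at least $r\ge m$. For $s=r^2$, the ball $B_s$ contains at least $cr^n$ disjoint translates of $B_{2r}$. Proposition \ref{merge} with $R=s^{2\lambda}$ therefore yields
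\[
\Pp_\rho(B_s\not\leftrightarrow S_{s^{2\lambda}})\le\exp(-cr^{n-\delta_0})+Cr^{4n\lambda}\exp(-cr^{\beta/4}).
\]
For large $r$ this implies \eqref{nohole}, and Proposition \ref{criterion} applies.

(ii) No $\rho'<\rho_c$ percolates in a slab. So (i) gives $\sigma_r(\rho_c)<r^{-\delta_0}$ for $r\ge r_0$. The estimate follows by monotonicity for $\rho\le\rho_c$, and from Proposition \ref{window} for $\rho\in[\rho_c,\rho^*]$. If $r<r_0$ or $\rho>\rho^*$, it follows from $\sigma_r\le C$.
\end{proof}

\section{Estimates for the permeability and the pressure}\label{flows}

From now on $\delta=\delta_0/2$. We turn the discrete minimizers into test functions on $U_\omega$.

\begin{lemma}\label{test}
Let $r,D$ be integers with $2\le2r\le D\le L-1$. There is a random function $\chi\in W^{1,\infty}(U_\omega)$ with $0\le\chi\le1$, $\chi=1$ on $\{x_1=0\}$ and $\chi=0$ for $x_1\ge D+1$, such that
\begin{equation}\label{test1}
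\E\int_{U_\omega}|\nabla\chi|^2dx\le CL^{n-1}D^{-1}\sigma_r(\rho).
\end{equation}
For every integer $D\in[2,L-1]$, one can choose $r$ so that
\begin{equation}\label{test2}
\E\int_{U_\omega}|\nabla\chi|^2dx\le CL^{n-1}D^{-1}\big[D^{-\delta}+(\rho-\rho_c)_+^\delta\big].
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1.} Let $f^x$ be the minimizer for the problem $\cC_r$ centered at $x$. For $h\in\Z$, define $F_h(z)=1$ if $z_1\le h$, and
\[
F_h(z)=\max\{f^x(z):\ x\in\{h\}\times r\Z^{n-1}\}\quad\text{if }z_1\ge h.
\]
The two definitions agree when $z_1=h$, and $F_h=0$ for $z_1\ge h+2r$. On every edge, $|\nabla F_h|^2\le\sum_x|\nabla f^x|^2$. So the expected energy of $F_h$ on the open edges in $[-1,L]^n$ is at most $C(L/r)^{n-1}r^{n-2}\sigma_r$.

Let $l=\lfloor D/(2r)\rfloor$ and $F=l^{-1}\sum_{i=0}^{l-1}F_{2ri}$. Then $F=1$ for $z_1\le0$ and $F=0$ for $z_1\ge D$. The gradients of the summands have disjoint supports. Hence the expected energy of $F$ on the same edges is at most $CL^{n-1}\sigma_r/(rl)\le CL^{n-1}\sigma_r/D$.

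\textbf{Step 2.} Let $z+(0,1)^n$ be a permeable cell in $U$, and let $y$ be one of its corners. Assign to this corner the average of $F$ over the cluster of $y-\{0,1\}^n$ that contains $z$. Define $\chi$ in the cell by multilinear interpolation. Two permeable cells with a common face assign the same values to their common corners. So $\chi$ is continuous in $U_\omega$, and it has the required boundary values. The values at the corners of the cell differ from $F(z)$ by at most the sum of $|\nabla F|$ over the open edges in $B_1(z)$. This proves \eqref{test1}.

For \eqref{test2}, take $r=\lfloor\min\{D/2,(\rho-\rho_c)_+^{-1/2}\}\rfloor$ and use Theorem \ref{network}(ii).
\end{proof}

\begin{theorem}\label{perm}
Let $n\ge3$, let $k_L$ be defined by \eqref{kL}, and let $\bar k(\rho)=\limsup_{L\to\infty}\E_\rho k_L$.
\begin{enumerate}
\item[\rm(i)] For all $L\ge1$ and $\rho\in[0,1]$,
\[
\E_\rho\,k_L\le C\big[L^{-\delta}+(\rho-\rho_c)_+^\delta\big].
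\]
In particular, $\E_{\rho_c}k_L\le CL^{-\delta}$ and $\bar k(\rho)\le C(\rho-\rho_c)_+^\delta$.
\item[\rm(ii)] If $\rho\le\rho^*$ and $\bar k(\rho)>0$, then $\rho$ percolates in the slab of half-width $C\,\bar k(\rho)^{-4\lambda/\delta_0}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) The test function $1-x_1/L$ gives $k_L\le1$. For $L\ge3$, use in \eqref{kL} the function of Lemma \ref{test} with $D=L-1$, and apply \eqref{test2}.

(ii) By (i), $\rho>\rho_c$. By \eqref{test1} with $D=L-1$, we have $\bar k(\rho)\le C\sigma_r(\rho)$ for every $r$. Hence the hypothesis of Theorem \ref{network}(i) holds for some $r$ with $r_0\le r\le C\bar k(\rho)^{-1/\delta_0}$.
\end{proof}

Part (ii) may be compared with the bound $\exp(C(\rho-\rho_c)^{-2})$ of \cite{DKT} for the critical slab thickness in the bond model. It shows that a power-law lower bound for $\bar k$ would make this thickness polynomial in $(\rho-\rho_c)^{-1}$.

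For the Forchheimer flows we assume:

\medskip
\textbf{(H)} The coefficients $a_i$ are bounded and measurable, and $a_i(x)\ge\underline a_i\ge0$ for deterministic constants $\underline a_i$ with $\underline a_0,\underline a_N>0$. The porosity is measurable and satisfies $0<\inf\phi\le\phi\le1$.
\medskip

The functions $a_i$ and $\phi$ may depend measurably on $\omega$ in any way. Neither $\sup a_i$ nor $\inf\phi$ enters the estimates. Put $a=\alpha_N/(\alpha_N+1)$. Weak solutions are understood in the usual sense for monotone operators. They take values in $W^{1,2-a}(U_\omega)$, and in the time-dependent case they are also continuous with values in $L^2(U_\omega)$.

A \emph{steady flow with mean gradient $J>0$} is a weak solution of \eqref{forch} and $\nabla\cdot v=0$, with $p=JL$ on $\{x_1=0\}$, $p=0$ on $\{x_1=L\}$, and no flux through the rest of $\partial U_\omega$. Its discharge per unit cross-section is
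\begin{equation}\label{discharge}
V=-L^{1-n}\int_{U_\omega}v\cdot\nabla f\,dx.
\end{equation}
Here $f$ is any function in $W^{1,2-a}(U_\omega)$ that equals $1$ on $\{x_1=0\}$ and $0$ on $\{x_1=L\}$. By the weak formulation, $V$ does not depend on $f$.

\begin{theorem}\label{forchthm}
Let $n\ge3$ and assume {\rm(H)}.
\begin{enumerate}
\item[\rm(i)] Every steady flow satisfies $V=0$ if $k_L=0$, and otherwise
\begin{equation}\label{law}
J\ge\sum_{i=0}^N\underline a_i\,k_L^{-1-\alpha_i/2}\,V^{1+\alpha_i}.
\end{equation}
In particular, $\E V\le C\underline a_0^{-1}J\,[L^{-\delta}+(\rho-\rho_c)_+^\delta]$.
\item[\rm(ii)] Let $p$ solve \eqref{ibvp} with $p_0=0$ and a constant $\psi$. Then for all $t>0$, with $\tau=t/\underline a_0$,
\begin{equation}\label{slow}
L^{1-n}\,\E\int_{U_\omega}\phi(x)p(x,t)^2dx\le C\psi^2\Big[1+\tau^{\frac1{2+\delta}}+(\rho-\rho_c)_+^{\delta/2}\,\tau^{\frac12}\Big].
\end{equation}
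\end{enumerate}
\end{theorem}
\begin{proof}
(i) Extend $v$ by zero to $U$. Taking $f=p/(JL)$ in \eqref{discharge} gives
\[
JV=L^{-n}\int_{U_\omega}g(x,|v|)|v|^2dx\ge\sum_{i=0}^N\underline a_iL^{-n}\int_U|v|^{2+\alpha_i}dx.
\]
Taking instead the competitors in \eqref{kL}, and using the Cauchy-Schwarz inequality, gives $V^2\le k_LL^{-n}\int_U|v|^2dx$. So $V=0$ if $k_L=0$. Otherwise Jensen's inequality yields
\[
L^{-n}\int_U|v|^{2+\alpha_i}dx\ge(V^2/k_L)^{1+\alpha_i/2},
\]
and \eqref{law} follows. The term $i=0$ and Theorem \ref{perm}(i) give the bound for $\E V$.

(ii) Let $\chi\in W^{1,\infty}(U_\omega)$ equal $1$ on $\Gamma$. Test the equation with $p-\psi\chi$. By Cauchy's inequality and $K\le1/\underline a_0$,
\[
\frac12\frac d{dt}\int_{U_\omega}\phi(p-\psi\chi)^2dx=-\int_{U_\omega}K\nabla p\cdot(\nabla p-\psi\nabla\chi)\,dx\le\frac{\psi^2}{4\underline a_0}\int_{U_\omega}|\nabla\chi|^2dx.
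\]
Integrating in time, we obtain
\begin{equation}\label{energy}
\int_{U_\omega}\phi\,p(x,t)^2dx\le\psi^2\int_{U_\omega}\big(4\chi^2+\tau|\nabla\chi|^2\big)dx.
\end{equation}
Let $D$ be the least integer that is at least $\max\{2,\ \tau^{1/(2+\delta)},\ (\rho-\rho_c)_+^{\delta/2}\tau^{1/2}\}$. If $D\ge L$, take $\chi=1$. Otherwise apply Lemma \ref{test} to each of the $2n$ faces of $U$, and let $\chi$ be the maximum of the resulting functions. In both cases, by \eqref{test2} and the choice of $D$, the expectation of the right-hand side of \eqref{energy} is at most $C\psi^2L^{n-1}D$. This is \eqref{slow}.
\end{proof}

By \eqref{law} and Theorem \ref{perm}, each term of the macroscopic resistance with $\underline a_i>0$ diverges at least like a power at the threshold, with probability close to one. The left-hand side of \eqref{slow}, divided by $\psi^2$, measures the depth to which the boundary pressure has penetrated. For Darcy flow in a homogeneous medium this depth is of order $t^{1/2}$ until it reaches $L$. At $\rho=\rho_c$ it is of order at most $t^{1/(2+\delta)}$ for large $t$, uniformly in $L$ and for every law \eqref{forch}.

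\end{document}
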